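\documentclass{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}

\title{Gaps in the diffraction spectrum of point patterns of finite local complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
It is proved that, in any dimension, the diffraction spectrum of a point pattern of finite local complexity either fills the whole reciprocal space or lies on finitely many families of equidistant parallel hyperplanes. The second case occurs exactly when the pattern is annihilated by a product of difference operators. Neither the Meyer property, nor repetitivity, nor any arithmetic condition is assumed. The result follows from a purely combinatorial alternative: either such an annihilator exists, or some finite sum of patterns of the hull, taken with signs, has a lexicographically first point.
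\end{abstract}

\section{Introduction}
Kalugin and Katz \cite{KK} have shown that the local rules of a tiling impose linear constraints on the partial amplitudes of its Bragg peaks. The strongest form of their constraints applies when the peaks are dense, and they end by asking for non-trivial local rules for which density can be excluded by their method. Behind this question lies a more basic one: how can a pattern of finite local complexity (FLC) fail to diffract in an open region of the reciprocal space? Such a region is called a {\em spectral gap}. Gaps also define stealthy hyperuniform structures \cite{TZS}, and they are present in every tiling of space by translates of a single function \cite{KL21}.
\par
There is one obvious way to produce a gap. Let $\Delta_v$ stand for the difference between the translation by $v$ and the identity. If a distribution of matter $\varrho$ in the $d$-dimensional Euclidean space $E$ satisfies
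\begin{equation}
\label{eq:ann}
\Delta_{v_1}\cdots\Delta_{v_r}\varrho=0
\end{equation}
for some non-zero vectors $v_1,\dots,v_r$, then its Fourier transform is supported on
\begin{equation}
\label{eq:planes}
\bigcup_{j=1}^r\left\{k\in E^*\mid k\cdot v_j\in\Z\right\}.
\end{equation}
We shall prove that for FLC patterns there is no other way. Thus a single gap, however small, confines the whole spectrum to a set of the form (\ref{eq:planes}). For patterns with pure point diffraction, this identifies the only possible obstruction to the density of Bragg peaks, and the obstruction is a local rule of finite range.
\par
In dimension one, an FLC pattern with a gap is periodic. For sequences this goes back to Szeg\H{o} and Helson (see \cite{BSW}), and for point sets on the line it is due to Iosevich, Kolountzakis and Lev \cite{IK,KL16}. The extension to stationary processes on $\Z^d$ was asked for in \cite{BSW}, and Lachi\`eze-Rey \cite{LR} obtained periodicity there when the spectrum is simply connected. Lev and Olevskii \cite{LO} proved that an FLC set with a uniformly discrete diffraction spectrum has a periodic diffraction. Another line of work starts from a finitely supported annihilator, or from a tiling equation, and derives identities like (\ref{eq:ann}). This was done on lattices in \cite{KS,Bh,GT21} and for Delone sets in \cite{HK}. FLC translational tilings of the plane are treated in \cite{DGGM}. Our task is to produce an annihilator from the gap alone, for patterns which need not lie in a lattice or in a Meyer set.
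\par
The proof uses Fourier analysis only once, to show that a measure with a gap cannot have a first point in a lexicographic order. The rest is combinatorial. As in the work of Boyle and Lind \cite{BL}, we consider patterns which agree on a half-space. As in that of Kari and Moutot \cite{KM}, we remove their discrepancies by difference operators. The difficulty is that each operator makes the pattern more complex and may reveal new discrepancies, so that the process has no apparent reason to stop. To make it stop, we bound the {\em directions} of the required differences before choosing their lengths. This step borrows a property of minimal idempotents from the algebraic proof of van der Waerden's theorem \cite{BFHK} (see also \cite{Gl}).
\par
Section \ref{sec:model} describes the class of patterns under study. The main results (Theorems \ref{thm:corner} and \ref{thm:gap}) are stated in Section \ref{sec:corners}, where the second is deduced from the first. Sections \ref{sec:frames}--\ref{sec:removal} contain the proof of Theorem \ref{thm:corner}. Section \ref{sec:examples} applies the results to random tilings, forbidden symmetries and translational tilings.

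\section{The model}
\label{sec:model}
Let $\Lambda\subset E$ be an FLC Delone set containing the origin. Any two points $l,l'$ of $\Lambda$ are joined by a chain of $O(1+|l-l'|)$ points of $\Lambda$, whose steps belong to a fixed finite set. Therefore the group $L$ generated by $\Lambda$ is finitely generated, and for a norm $\|\cdot\|$ on $L\otimes\R$ one has \cite{La}
\begin{equation}
\label{eq:sheet}
\|l-l'\|\le C\left(1+|l-l'|\right).
\end{equation}
Here $|\cdot|$ is the Euclidean norm of $E$. This inequality is all that we shall need.
\begin{definition}
Let $L\subset E$ be a finitely generated subgroup. A {\em sheet} with constant $C$ is a subset of $L$ any two points of which satisfy (\ref{eq:sheet}). A {\em family} is a set $\Y$ of functions from $L$ to a finite subset of $\C$, such that:
\begin{itemize}
\item $\Y$ is invariant under translations by $L$ and closed under pointwise convergence;
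\item for some $\kappa$ and $C$, every element of $\Y$ is supported on a union of $\kappa$ sheets with constant $C$.
\end{itemize}
We denote by $\Y_n$ the set of sums of $n$ elements of $\Y\cup(-\Y)\cup\{0\}$.
\end{definition}
The set $\Y_n$ is again a family, with $\kappa n$ sheets. A sheet is uniformly discrete in $E$, so a function $z\in\Y_n$ can be identified with the translation bounded measure $\sum_l z(l)\delta_l$. We regard $z$ as vanishing outside $L$. The decorated tilings of \cite{KK} give functions supported on a single sheet, once the positions of the decorations are added to $L$.
\par
Fix $C$ and a finite set of weights, and let $\Omega$ consist of all translates, by vectors of $E$, of functions with these weights supported on one sheet. This space is compact in the vague topology. Two of its elements are close when they coincide on a large ball after a small translation. By (\ref{eq:sheet}), {\em a non-zero pointwise limit of elements of $\Omega$ supported on $L$ is also their vague limit}. A translation invariant probability measure $\mu$ on $\Omega$, for instance one carried by the hull of a given pattern, has a diffraction measure $\eta$. It is defined by
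\begin{equation}
\label{eq:eta}
\int_\Omega|(\varrho*\varphi)(0)|^2\dd\mu(\varrho)=\int_{E^*}|\widehat\varphi|^2\dd\eta
\end{equation}
for all Schwartz functions $\varphi$.
\par
We write $(T_vz)(l)=z(l+v)$ and $\Delta_v=T_v-1$. A {\em list} is a finite sequence $V$ of non-zero vectors of $L$, and $\Delta_V=\prod_{v\in V}\Delta_v$. The functions $fz$, where $f$ belongs to the algebra $\C[L]$ generated by the translations, will be called {\em derivatives} of $z$. For a subgroup $M\subset L$, let $I_M$ be the ideal generated by $\Delta_v$, $v\in M$. A {\em lattice in} a subspace $F$ is a discrete subgroup of $L$ spanning $F$. Three elementary facts will be used repeatedly:
\begin{itemize}
\item[(E1)] If $y$ is bounded and $\Delta_v^2y$ vanishes on a set $X$ with $X+v\subset X$, then so does $\Delta_vy$. Indeed, a bounded arithmetic progression is constant.
\item[(E2)] The periods of a non-zero function with locally finite support form a discrete group. So if such a function on $F$ is invariant under a lattice $M$ in $F$, all its periods belong to $\Q M$.
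\item[(E3)] If a product of ideals annihilates $y\ne0$, then one of the factors annihilates a non-zero derivative of $y$. This derivative is obtained by applying elements of the other factors.
\end{itemize}

\section{Corners and spectral gaps}
\label{sec:corners}
Let $\theta_1,\dots,\theta_r\in E^*$ be linearly independent, $0\le r\le d$. They define the {\em lexicographic half-space} $P$, consisting of the points at which the first non-zero value among $\theta_1,\dots,\theta_r$ is negative. We call $F=\bigcap_j\ker\theta_j$ the {\em edge} of $P$ and $\theta_1$ its {\em leading form}. For $r=0$ one has $P=\varnothing$ and $F=E$.
\par
Equivalently, $P$ is a convex cone such that $E=P\sqcup F\sqcup(-P)$ for a subspace $F$ with $P+F=P$. It follows that the pointwise limit of a sequence $P_j$ along an ultrafilter is again a lexicographic half-space. Its edge $F$ is contained in $F_j$ for almost all $j$.
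\begin{definition}
A function has a {\em corner} along $F$ if it vanishes on a lexicographic half-space with edge $F$, but does not vanish identically on $F$. The dimension of the corner is $\dim F$.
\end{definition}
Thus a corner of dimension zero means that the origin is the first point of the support in some lexicographic order.
\begin{theorem}
\label{thm:corner}
For any family $\Y$, exactly one of the following holds:
\begin{itemize}
\item[(a)] there is a list $V$ such that $\Delta_V\Y=0$;
\item[(b)] for some $n$, an element of $\Y_n$ has a corner of dimension zero.
\end{itemize}
\end{theorem}
The two cases exclude each other. Indeed, replacing $v$ by $-v$ multiplies $\Delta_v$ by a unit of $\C[L]$. So, given a corner of dimension zero of $z$, we may assume that $V\subset P$, and then $\Delta_Vz(0)=\pm z(0)\neq0$. It is the existence part which will occupy us.
\par
The link with diffraction is a classical form of the uncertainty principle.
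\begin{proposition}
\label{prop:riesz}
Let $z$ be a bounded function supported on finitely many sheets. If $\widehat z$ vanishes on a non-empty open set, then $z$ has no corner of dimension zero.
\end{proposition}
\begin{proof}
For $d=0$ the hypothesis means that $z=0$. Let $d>0$ and suppose that there is such a corner. Write $E=H\times\R$, where $H$ is the kernel of the leading form, so that $z(x,s)=0$ for $s<0$. Let $\widehat z$ vanish on an open box $U\times I$. For a smooth $\psi$ with compact support in $U$, the measure
$$
\sum_{(x,s)}z(x,s)\,\widehat\psi(x)\,\delta_s
$$
is translation bounded and supported on a half-line. Its Fourier transform is therefore the boundary value of a function holomorphic in a half-plane. Since this transform vanishes on $I$, the measure is zero. In particular, it has no atom at $s=0$, which means that the Fourier transform of $z|_H$ vanishes on $U$. But $z|_H$ has a corner of dimension zero in $H$, and we conclude by induction.
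\end{proof}
\begin{theorem}
\label{thm:gap}
Let $\varrho$ be a Dirac comb with finitely many distinct weights, carried by an FLC Delone set in $E$. Then $\widehat\varrho$ vanishes on some non-empty open set if and only if $\varrho$ satisfies an identity of the form (\ref{eq:ann}). Consequently, $\supp\widehat\varrho$ either equals $E^*$ or is contained in a set of the form (\ref{eq:planes}).
\end{theorem}
\begin{proof}
Only the direct implication needs a proof. Translate $\varrho$ so that it is supported on $L$, and let $\Y$ be the pointwise closure of its $L$-orbit. The non-zero elements of $\Y$ are vague limits of translates of $\varrho$. Hence all elements of all $\Y_n$ share the gap of $\varrho$. Proposition \ref{prop:riesz} excludes case (b) of Theorem \ref{thm:corner}.
\end{proof}
By (E1), vectors with a rational ratio in (\ref{eq:ann}) can be replaced by one common multiple. The decomposition lemma of Kari and Szabados \cite{KS}, applied to the free abelian group $L$, then gives $\varrho=\varrho_1+\dots+\varrho_r$ with $\Delta_{v_j}\varrho_j=0$. The summands are functions on $L$ and need not be bounded.
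\begin{corollary}
\label{cor:diffraction}
Let $\mu$ be a translation invariant probability measure on $\Omega$. If its diffraction measure $\eta$ vanishes on a non-empty open set, then there is a list $V$ such that $\Delta_V$ annihilates every pattern in $\supp\mu$, and $\eta$ is carried by the corresponding set (\ref{eq:planes}). In particular, if $\eta$ is pure point, the Bragg peaks are either dense in $E^*$ or confined to such a set.
\end{corollary}
\begin{proof}
Let $\widehat\varphi$ be supported in the gap. By (\ref{eq:eta}) and continuity, $(\varrho*\varphi)(0)=0$ for all $\varrho\in\supp\mu$. So all these patterns have the same gap. Those which are supported on $L$ form a family, together with zero, and the others are their translates. Proposition \ref{prop:riesz} and Theorem \ref{thm:corner} provide $V$. Applying (\ref{eq:eta}) to $\Delta_V\varphi$, with $\varphi$ arbitrary, gives the statement about $\eta$.
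\end{proof}

\section{The scheme of the induction}
\label{sec:frames}
Theorem \ref{thm:corner} is trivial for $d=0$. From here to the end of Section \ref{sec:removal}, we assume that $d\ge1$, that the theorem holds in smaller dimensions, and that $\Y$ is a family for which (b) fails. The hypothesis on smaller dimensions enters only through the following statement.
\begin{proposition}
\label{prop:visible}
For every $n$ there is a list $V$ with the following property. If $z\in\Y_n$ vanishes on a lexicographic half-space with edge $F\neq E$, then $\Delta_{V\cap F}z$ vanishes on $F$.
\end{proposition}
\begin{proof}
First fix the half-space $P$. The restrictions to $F$ of the elements of $\Y_n$ vanishing on $P$ form a family on $L\cap F$. Case (b) fails for it, since a lexicographic half-space of $F$ joined to $P$ is a lexicographic half-space of $E$. So this family is annihilated by some $\Delta_{V_P}$ with $V_P\subset F$. By (E1) we may assume that $V_P$ has no repetitions.
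\par
Let now $V_j$ be finite sets increasing to $L\setminus\{0\}$. Suppose that each of them fails, for some $z_j$ and $P_j$. Let $P$ be the limit of $P_j$ along a non-principal ultrafilter. Its edge is not $E$, and $V_P\subset V_j\cap F_j$ for almost all $j$. After translating $z_j$ along $F_j$, we therefore have $\Delta_{V_P}z_j(0)\ne0$. The limit $z$ of $z_j$ vanishes on $P$ and satisfies $\Delta_{V_P}z(0)\neq0$, which is a contradiction.
\end{proof}
A {\em lattice ideal} is a finite, possibly empty, product of ideals $I_M$, where the groups $M$ are lattices in $E$. The next proposition says that one function cannot use many of the factors. In its statement the word {\em null} may be given either of two meanings: identically zero, or zero on $\{\theta<-t\}$ for some $t$, where $\theta\neq0$ is a fixed linear form.
\begin{proposition}
\label{prop:count}
For every lattice ideal $J$ there is a finite set of lattices in $E$ with the following property. Let $z$ be a bounded function supported on $r$ sheets, and let $\mathfrak a\subset\C[L]$ be an ideal such that $J\mathfrak az$ consists of null functions. Then so does $J'\mathfrak az$, for some product $J'$ of at most $r$ ideals $I_M$ with $M$ in this set.
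\end{proposition}
\begin{proof}
Replace commensurable lattices in $J$ by their intersection. By (E1), repeated factors can then be dropped, which leaves pairwise incommensurable lattices. Let $I_{M_1}\cdots I_{M_u}$ be a minimal subproduct which makes $\mathfrak az$ null.
\par
For each $a\le u$, minimality gives a derivative $y_a$ of $z$ which is not null, while $I_{M_a}y_a$ is null. Hence $y_a$ is a non-zero constant on the part of some coset of $M_a$ lying in a half-space $\{\theta<-t\}$. (For the first meaning of ``null'', take any $\theta\neq0$.)
\par
Let $\lambda_a:E\to L\otimes\R$ be the linear map which extends the inclusion of $M_a$ in $L$. These maps are distinct, as the lattices are incommensurable. Choose $e\in E$ such that $\theta(e)<0$ and all $\lambda_a(e)$ are distinct. For $\tau\to+\infty$, the support of $z$ contains points $l_a$ with
$$
|l_a-\tau e|=O(1),\qquad\|l_a-\tau\lambda_a(e)\|=O(1).
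$$
By (\ref{eq:sheet}), for large $\tau$ no two of them belong to the same sheet. Thus $u\le r$.
\end{proof}
We shall prove (a) by a second induction, downward in the number of periods which the functions already have. Functions defined on a half-space have to be included in it.
\begin{definition}
A {\em frame} is a triple $(\xi,t,\Gamma)$, where $\xi\in E^*$ (possibly zero), $t\ge0$, and $\Gamma$ is a subgroup of $L_0=L\cap\ker\xi$. Its rank is the rank of $\Gamma$, and its domain is $D=L\cap\{\xi\le0\}$. We denote by $\ZZ_n$ the set of restrictions to $D$ of those $z\in\Y_n$ which vanish on $\{\xi<-t\}$ and are $\Gamma$-periodic on $D$. For a list $W\subset L_0$ we put
$$
\ZZ_n^W=\{z\in\ZZ_n\mid\Delta_Wz=0\}.
$$
\end{definition}
The sets $\ZZ_n$ and $\ZZ_n^W$ are compact and stable under $T_l$ for $l\in D$. For $\xi=0$, the set $\ZZ_n$ simply consists of the $\Gamma$-periodic elements of $\Y_n$.
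\par
Given a frame and a list $V$, an {\em operator of type $V$} is a product
$$
s=\prod_{v\in V\cap L_0}\Delta_{N_vv}
$$
with non-zero integers $N_v$. The essential point is that $s$ maps $\ZZ_n$ to $\ZZ_{2^{|V|}n}$, {\em however large the integers $N_v$ are}.
\par
We call a set of functions on $D$ {\em $V$-trivial} if it is annihilated by $Js$, for some operator $s$ of type $V$ and some lattice ideal $J$. For $\xi\ne0$ we require $J$ to be the empty product. Since $\Delta_v$ divides $\Delta_{Nv}$, a finite union of $V$-trivial sets is $V$-trivial. Consider the following statements:
\begin{itemize}
\item[$\mathsf P(i)$:] For every $n$ there is a list $V$ such that $\ZZ_n$ is $V$-trivial in every frame of rank $i$.
\item[$\mathsf Q(i)$:] For every $n$ there is a list $V$ such that $\ZZ_n^W$ is $V$-trivial in every frame of rank $i$, for every list $W\subset L_0\setminus\Q\Gamma$.
\end{itemize}
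Here $s$ and $J$ may depend on the frame and on $W$, but $V$ may not. Both statements are void when $i$ exceeds the rank of $L$.

\section{Functions with a known annihilator}
\label{sec:known}
This section uses the semigroup $\beta G$ of ultrafilters on an abelian group $G$. The necessary facts are collected in Appendix A.
\begin{proposition}
\label{prop:Q}
If $\mathsf P(i')$ holds for all $i'>i$, then $\mathsf Q(i)$ holds.
\end{proposition}
\begin{proof}
Let $G$ be the subgroup of $L_0/\Gamma$ generated by $W$. It acts on $\ZZ_n^W$ by translations. Its rank $j$ is at most that of $L$, so it suffices to find a list for each value of $j$. We argue by induction on $j$. If $j=0$, then $W$ is empty and $\ZZ_n^W=\{0\}$.
\par
Let $j\ge1$. We first prove the following claim for $r=j,j-1,\dots,0$.
\begin{quote}
For every $n$ there is a list $V$, independent of the frame and of $W$, with the following property. Let $K\subset G$ be generated by $r$ elements of $W$ which are independent in $G$. Then the set of all functions
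\begin{equation}
\label{eq:b}
b=(q-p)z
\end{equation}
is $V$-trivial, where $z\in\ZZ_n^W$, $q$ is a minimal idempotent of $\beta K$, and $p\le q$ is a minimal idempotent of $\beta G$.
\end{quote}
If $r=j$, then $K$ has finite index in $G$. So $p\in\beta K$, whence $p=q$ and $b=0$.
\par
Let $r<j$. The function (\ref{eq:b}) belongs to $\ZZ_{2n}^W$ and satisfies
\begin{equation}
\label{eq:qp}
qb=b,\qquad pb=0.
\end{equation}
Let $W'$ consist of the elements of $W$ which have a non-zero multiple in $K$. For each $w\in W\setminus W'$, choose a minimal idempotent $q_w\le q$ of $\beta(K\oplus\Z w)$, and then a minimal idempotent $p_w\le q_w$ of $\beta G$. The claim for $r+1$ and $2n$ gives a list $V_1$, an operator $s_1$ of type $V_1$ and a lattice ideal $J_1$ such that
\begin{equation}
\label{eq:layer}
J_1s_1(q_w-p_w)b=0.
\end{equation}
The same $s_1$ and $J_1$ serve for all $b$ and $w$.
\par
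Suppose that $y=fs_1b$, with $f\in J_1\cap\C[L_0]$, has a period $w\in W\setminus W'$. Let $\pi:K\oplus\Z w\to K$ be the projection. Then $\pi(q_w)$ is an idempotent of $\beta K$ below $q$, so it equals $q$. As $y$ is $w$-periodic, (\ref{eq:qp}) gives
$$
q_wy=\pi(q_w)y=qy=y.
$$
By (\ref{eq:layer}) we also have $p_wy=y$, and by (\ref{eq:qp}) we have $py=0$. Since $p_w$ is minimal, $p_w=upp_w$ for some $u\in\beta G$. Therefore $y=upy=0$.
\par
Since $\Delta_Wb=0$, it now follows from (E3) that
$$
J_1\Delta_{W'}s_1b=0.
$$
By Proposition \ref{prop:count}, $J_1$ can be replaced here by a product $J'$ of at most $2\kappa n$ factors, taken from a finite set which does not depend on $b$. (For $\xi\ne0$ there is nothing to replace.) The ideal $J'$ is generated by products $g$ of at most $2\kappa n$ differences. For each of them,
$$
gs_1b\in\ZZ_{n'}^{W'},\qquad\text{where }n'=2^{2\kappa n+|V_1|+1}n.
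$$
The group generated by $W'$ in $L_0/\Gamma$ has rank $r<j$. So, by induction on $j$, the set $\ZZ_{n'}^{W'}$ is $V_2$-trivial for a list $V_2$ depending only on $n'$. Hence the claim holds for the concatenation of $V_1$ and $V_2$.
\par
For $r=0$ we have $q=1$. The claim then provides $V$, $s$ and $J$ such that $Js(1-p)\ZZ_n^W=0$ for all minimal idempotents $p$ of $\beta G$. Let $f$ be one of finitely many generators of $J$. Every point of the compact set $fs\ZZ_n^W$ is fixed by all minimal idempotents. By Appendix A, its elements have only finitely many distinct restrictions to the group $\Z W$ generated by $W$. These restrictions are therefore periodic under $N\Z W$ for some $N\geq1$. As the set is stable under $T_l$ for $l\in D$, its elements are $N\Z W$-periodic on the whole of $D$. Taking $N$ common to all generators, we obtain
$$
JI_{\Gamma'}s\ZZ_n^W=0,\qquad\text{where }\Gamma'=\Gamma+N\Z W.
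$$
We apply Proposition \ref{prop:count} once more. For $z\in\ZZ_n^W$, it replaces $J$ by an ideal from a finite collection, generated by products $g$ of at most $\kappa n$ differences. The functions $gsz$ belong to the set $\ZZ_{n''}$ of the frame $(\xi,t,\Gamma')$, with $n''=2^{\kappa n+|V|}n$. This frame has rank $i+j>i$. It remains to append to $V$ the list given by $\mathsf P(i+j)$ for $n''$.
\end{proof}
Statement $\mathsf Q(i)$ restricts the periods which can appear at a corner. Note that the list in the next proposition depends neither on $W$ nor on $f$.
\begin{proposition}
\label{prop:directions}
Assume $\mathsf Q(i)$. For every $n$ there is a list $V$ with the following property. Let $z\in\Y_n$, and let $P$ be a lexicographic half-space with edge $F\ne E$ and leading form $\theta$. Suppose that:
\begin{itemize}
\item on $\{\theta\le0\}$, the function $z$ is periodic under a group $\Gamma\subset L\cap\ker\theta$ of rank $i$, and is annihilated by $\Delta_W$ for a list $W\subset\{\theta\le0\}\setminus\Q\Gamma$;
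\item for some linear combination $f$ of translations $T_l$ with $\theta(l)\le0$, the function $fz$ vanishes on $P$, and its restriction to $F$ is non-zero and periodic under a lattice $M$ in $F$.
\end{itemize}
Then $\Q M$ contains a vector of $V$.
\end{proposition}
\begin{proof}
Let $V_1$ be given by $\mathsf Q(i)$ for $n$. Every limit of functions $T_lz$ with $\theta(l)\to-\infty$ belongs to the set $\ZZ_n^W$ of the frame $(0,0,\Gamma)$. So all these limits are annihilated by $Js_1$, where $s_1$ has type $V_1$ and $J$ is a lattice ideal. By compactness, all elements of $Js_1z$ vanish on some half-space $\{\theta<-t\}$. We choose the signs of the vectors occurring in $s_1$ so that they lie in $P\cup F$.
\par
Apply Proposition \ref{prop:count} with the second meaning of ``null''. Each lattice in $E$ contains a vector on which $\theta$ is negative. We thus find a list $U\subset\{\theta<0\}$ of at most $\kappa n$ vectors such that $z_1=\Delta_Us_1z$ vanishes on a half-space $\{\theta<-t\}$, with a possibly larger $t$.
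\par
On $\{\theta\le0\}$, the function $z_1$ is still $\Gamma$-periodic and annihilated by $\Delta_W$. If $\theta(w)<0$, then $\Delta_w$ is injective on those functions on $\{\theta\le0\}$ which vanish for $\theta<-t$. So the factors with $\theta(w)<0$ can be dropped, and $z_1$ belongs to the set $\ZZ_{n'}^{W\cap\ker\theta}$ of the frame $(\theta,t,\Gamma)$, where $n'=2^{\kappa n+|V_1|}n$. Let $V_2$ be given by $\mathsf Q(i)$ for $n'$. Then $s_2z_1=0$ on $\{\theta\le0\}$ for an operator $s_2$ of type $V_2$, whose vectors we also take in $P\cup F$. Hence
\begin{equation}
\label{eq:kill}
s_2\Delta_Us_1(fz)=0\quad\text{on }F.
\end{equation}
\par
Consider the property of vanishing on $P$ and being non-zero and $M$-periodic on $F$. It is preserved by $\Delta_v$ for $v\in P$, since on $P\cup F$ this operator only changes the sign of such a function. By (E2), it is also preserved for $v\in F\setminus\Q M$. So (\ref{eq:kill}) is possible only if a vector of $V_1$ or $V_2$ lies in $\Q M$.
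\end{proof}

\section{Removal of corners}
\label{sec:removal}
We now choose the lengths of the differences, and remove the corners in order of increasing dimension.
\begin{proposition}
\label{prop:P}
$\mathsf Q(i)$ implies $\mathsf P(i)$.
\end{proposition}
\begin{proof}
If $\Gamma$ is not discrete, then $\ZZ_n=\{0\}$. If $\Gamma$ is a lattice in $E$, then $\xi=0$ and $I_\Gamma\ZZ_n=0$. So we may assume that $\Gamma$ is discrete and $i<d$.
\par
We shall say that a property holds for {\em generic} frames if it holds whenever $\Q\Gamma$ avoids a certain finite subset of $L\setminus\{0\}$, which depends on $n$ but not on the frame. It is enough to treat generic frames. Indeed, if $v\in\Q\Gamma$, then some $\Delta_{Nv}$ annihilates $\ZZ_n$, so the exceptional vectors can be appended to the list at the end.
\par
In this proof we consider only corners whose half-space $P$ contains $\{\xi<0\}$. For them $L\cap(P\cup F)\subset D$ and $L\cap F\subset L_0$. The edge of any corner of a $\Gamma$-periodic function contains $\Gamma$, since otherwise a period would carry a point of the support from $F$ into $P$. We shall prove two series of statements:
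\begin{itemize}
\item[$\mathsf A(m)$:] For every $n$ there is a list $V$ such that, in generic frames, there is an operator $s$ of type $V$ for which no element of $s\ZZ_n$ has a corner of dimension at most $m$.
\item[$\mathsf B(m)$:] For every $n$ there is a list $V$ such that, in generic frames, there are an operator $s$ of type $V$ and a finite set $\mathcal L$ of subgroups of $L$ with two properties. First, no element of $s\ZZ_n$ has a corner of dimension less than $m$. Second, if $y\in s\ZZ_n$ has a corner along $F$ and $\dim F=m$, then $y|_F$ is annihilated by a product of ideals $I_M$, where the groups $M\in\mathcal L$ are lattices in $F$.
\end{itemize}

{\em Step 1: $\mathsf A(i)$ holds, with the empty list.} If $z\in\ZZ_n$ has a corner of dimension at most $i$, then $\Gamma$ is a lattice in its edge $F$. By Proposition \ref{prop:visible} and (E3), a non-zero derivative of $z|_F$ has a period belonging to a list which depends only on $n$. By (E2) this period lies in $\Q\Gamma$, so the frame is not generic.

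{\em Step 2: $\mathsf A(m-1)$ implies $\mathsf B(m)$ for $i<m\le d$.} Put $n'=2^{\kappa n}n$, and take $V$ and $s$ from $\mathsf A(m-1)$ for $n'$.
\par
Only finitely many $m$-dimensional subspaces are edges of corners in $s\ZZ_{n'}$. Otherwise, take corners with pairwise distinct edges, translate them so that the functions are non-zero at the origin, and pass to the limit along a non-principal ultrafilter. The limit has a corner of dimension less than $m$, which is impossible.
\par
Fix one of these edges $F$. We claim that there is a radius $R$ with the following property:
\begin{quote}
If $y\in s\ZZ_{n'}$ vanishes on a half-space $P\supset\{\xi<0\}$ with edge $F$, and on a ball of radius $R$ in $F$, then it vanishes on $F$.
\end{quote}
Suppose not, and take counterexamples with $R\to\infty$. Enlarge each ball until it touches the support, and translate the point of contact to the origin. In the limit we get an element of $s\ZZ_{n'}$ which is non-zero at the origin. It vanishes on a lexicographic half-space with edge $F$, and also on an open half-space of $F$ bounded by a hyperplane through the origin. This is a corner of dimension $m-1$, a contradiction.
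\par
Let now $y=sz$, with $z\in\ZZ_n$, have a corner along $F$. Split $z$ into $\kappa n$ parts, each supported on one sheet. The operator $s$ is fixed. So $y|_F$ is a sum of $\kappa n$ functions, each supported on one sheet, whose constants and sets of values do not depend on $z$. Proposition \ref{prop:recurrence} of Appendix B gives bases $B_1,\dots,B_r$ of $F$, with $r\le\kappa n$, taken from a finite collection, such that
$$
\Delta_{v_1}\cdots\Delta_{v_r}y\qquad(v_b\in B_b)
$$
vanishes on a ball of radius $R$ in $F$. This function belongs to $s\ZZ_{n'}$ and vanishes on $P$, so it vanishes on $F$. We take for $\mathcal L$ the set of lattices generated by the bases of these collections.

{\em Step 3: $\mathsf B(m)$ implies $\mathsf A(m)$ for $i<m<d$.} Let $V_1$ be given by Proposition \ref{prop:directions} for $n$. Let $V_2$, $s_2$ and $\mathcal L$ be given by $\mathsf B(m)$ for $2^{|V_1|}n$. Only now do we choose an integer $N\geq1$, such that
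\begin{equation}
\label{eq:N}
Nv\in M\quad\text{whenever }v\in V_1,\ M\in\mathcal L\text{ and }v\in\Q M.
\end{equation}
Let $s_1=\prod_{v\in V_1\cap L_0}\Delta_{Nv}$ and $y=s_2s_1z$, where $z\in\ZZ_n$. By $\mathsf B(m)$, the function $y$ has no corner of dimension less than $m$. Suppose that it has one of dimension $m$, with half-space $P$, edge $F$ and leading form $\theta$. By (E3), there is $g\in\C[L\cap F]$ such that $gy$ is non-zero on $F$ and periodic there under a lattice $M\in\mathcal L$. It still vanishes on $P$.
\par
Let us check that Proposition \ref{prop:directions} applies. Regard $z$ as an element of $\Y_n$. After changing the signs of some vectors, we can write $y=\pm\Delta_Uz'$, where $U\subset\{\theta\le0\}$ and $z'$ is a translate of $z$. If $\xi\ne0$, then $\theta$ is a positive multiple of $\xi$ and no change is needed, so $z'=z$. In both cases $z'$ is $\Gamma$-periodic on $\{\theta\le0\}$, and $\Gamma\subset F\subset\ker\theta$. Next, $y$ vanishes on $\{\theta<0\}$. Proposition \ref{prop:visible} therefore gives a list $V_0$, depending only on $n$, such that $\Delta_{V_0\cap\ker\theta}\,y=0$ on $\{\theta\le0\}$. Thus $z'$ is annihilated there by $\Delta_W$, where $W\subset\{\theta\le0\}$ consists of multiples of vectors of $V_0$, $V_1$ and $V_2$. In a generic frame, none of them lies in $\Q\Gamma$.
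\par
Proposition \ref{prop:directions}, with $f=g\Delta_U$, now shows that some $v\in V_1$ lies in $\Q M$. By (\ref{eq:N}), $\Delta_{Nv}gy=0$ on $F$. On the other hand, $v\in L\cap F\subset L_0$, so $\Delta_{Nv}$ is a factor of $s_1$. Hence $gy=\Delta_{Nv}u$ for a bounded function $u$. By (E1), $gy=0$ on $F$, which is a contradiction.

{\em Step 4.} Steps 1--3 yield $\mathsf A(d-1)$ and $\mathsf B(d)$. If $\xi=0$, every non-zero function has a corner along $E$, with $P=\varnothing$. So $\mathsf B(d)$ says that $s\ZZ_n$ is annihilated by a lattice ideal.
\par
If $\xi\neq0$, take $s$ from $\mathsf A(d-1)$, and suppose that $y\in s\ZZ_n$ is non-zero. The form $\xi$ is bounded below on the support of $y$. Let $l_j$ be points of this support along which $\xi$ tends to its infimum. Any limit point of $T_{l_j}y$ belongs to $s\ZZ_n$, vanishes on $\{\xi<0\}$ and is non-zero at the origin. This is a corner of dimension $d-1$, which is impossible. Hence $s\ZZ_n=0$.
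\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:corner}]
By Propositions \ref{prop:Q} and \ref{prop:P} and downward induction on $i$, statement $\mathsf P(0)$ holds. In the frame $(0,0,\{0\})$ it says that $Js\Y=0$, where $J$ is a lattice ideal and $s$ is a product of differences. Choosing one non-zero vector in each lattice of $J$, we obtain (a).
\end{proof}

\section{Examples}
\label{sec:examples}
\subsection{Random tilings and forbidden symmetries}
Consider an ergodic translation invariant probability measure $\mu$ on a compact space of FLC tilings. It may describe a quasiperiodic, a substitution or a random tiling. Let $L$ be the group generated by the edges. For a tiling $\mathcal T$ and $x\in E$, let $h(\mathcal T,x)\in L\subset L\otimes\R$ be the vector joining the vertex nearest to $0$ to the vertex nearest to $x$, ties being broken lexicographically. This is a cocycle with $\|h\|=O(1+|x|)$. Therefore its mean
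$$
\lambda(x)=\int h(\mathcal T,x)\dd\mu(\mathcal T)
$$
is a linear map $E\to L\otimes\R$, the average slope of the lifted tiling. The rational part of the slope is the group
$$
\Gamma_\mu=\{l\in L\mid\lambda(l)=l\text{ in }L\otimes\R\}.
$$
It is discrete in $E$, because $\|l\|=O(|l|)$ on it.
\begin{corollary}
\label{cor:slope}
If $\Gamma_\mu=\{0\}$, then for every decoration of the prototiles by finitely many weighted points, the diffraction measure is either zero or has full support. This is the case when the distribution of the vertex set has icosahedral symmetry in dimension three, or $N$-fold symmetry with $N=5$ or $N\ge7$ in dimension two.
\end{corollary}
\begin{proof}
For $v\in E$, the ergodic theorem shows that $h(\mathcal T,jv)/j$ converges almost surely as $j\to\pm\infty$. The limit does not change when $\mathcal T$ is translated, so it equals $\lambda(v)$.
\par
Suppose that the diffraction measure is non-zero and has a gap. By Corollary \ref{cor:diffraction} and (E3), there is a vector $v\ne0$ such that, with positive probability, a non-zero derivative of the decorated pattern has period $v$. Then finitely many translates of the vertex set cover a progression $x+\Z v$. So the vertex set contains infinitely many points of a progression with step $v$. Replacing $v$ by a multiple, we may assume that $v\in L$. Then $h(\mathcal T,jv)=jv+O(1)$ in $L\otimes\R$ for infinitely many $j$, whence $v\in\Gamma_\mu$.
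\par
For the last assertion, take for $L$ a group containing the edges and invariant under the symmetries. The description of $\lambda$ as a limit shows that $\Gamma_\mu$ is invariant too. None of the listed symmetry groups preserves a non-zero discrete subgroup.
\end{proof}
In particular, an ergodic square-triangle tiling with twelve-fold symmetry cannot be made stealthy by any non-zero decoration. The same holds for tilings by Penrose rhombi or by golden rhombohedra with the corresponding symmetry. No bound on the phason fluctuations is needed.

\subsection{Tilings by translates of a function}
\begin{corollary}
Let $f\in L^1(E)$ be non-zero, and let $\Lambda$ be an FLC Delone set such that $\sum_{l\in\Lambda}f(x-l)$ is constant almost everywhere. Then $\varrho=\sum_{l\in\Lambda}\delta_l$ satisfies an identity of the form (\ref{eq:ann}).
\end{corollary}
\begin{proof}
Let $\widehat\varphi$ be smooth and compactly supported in the non-empty open set $\{\widehat f\ne0\}\setminus\{0\}$. By Wiener's lemma, $\varphi=g*f$ with $g\in L^1(E)$. So $\varphi*\varrho$ is constant. Its spectrum avoids the origin, hence it is zero, and Theorem \ref{thm:gap} applies.
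\end{proof}
For $d=1$ this is the periodicity theorem of \cite{IK,KL16}, from which the use of Wiener's lemma is taken.

\subsection{Sharpness}
For $d\ge2$, the identity (\ref{eq:ann}) cannot be improved to periodicity. The following example is given in \cite{KS}. For irrational $\alpha$, the function
$$
z(a,b)=\lfloor(a+b)\alpha\rfloor-\lfloor a\alpha\rfloor-\lfloor b\alpha\rfloor
$$
on $\Z^2$ takes the values $0$ and $1$ and has no period, but it is annihilated by $\Delta_{(1,0)}\Delta_{(0,1)}\Delta_{(1,-1)}$. The aperiodic tile of Greenfeld and Tao \cite{GT24} shows that, in high dimension, local rules can force a gap while excluding all fully periodic tilings. Nor does a gap imply the Meyer property. The set $\{(a+\alpha c_b,b)\mid a,b\in\Z\}$ has finite local complexity and is annihilated by $\Delta_{(1,0)}$ whenever $c_{b+1}-c_b\in\{0,1\}$, and for a random choice of these increments it is not a Meyer set.
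\par
Both hypotheses of Theorem \ref{thm:gap} are needed already for $d=1$. Kurasov and Sarnak \cite{KuSa} constructed a Delone set with a discrete spectrum which meets every arithmetic progression in a finite set. It does not have finite local complexity, and by (E3) it satisfies no identity (\ref{eq:ann}). Lev and Olevskii \cite{LO} constructed a comb with infinitely many distinct weights on a Meyer set, whose spectrum is nowhere dense but not discrete.

\section{Conclusions and discussion}
We have shown that a spectral gap of an FLC pattern always comes from an identity (\ref{eq:ann}). This identity can be checked on patches of bounded size. Hence, whenever a pattern has a gap, there are local rules of finite range which it obeys and which confine the diffraction of {\em every} pattern obeying them to the same set (\ref{eq:planes}). For pure point diffractive patterns, the absence of everywhere dense Bragg peaks can thus always be deduced from local rules, as envisaged in \cite{KK}.
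\par
Our results concern the full diffraction measure. When a continuous component is present, they do not describe the pure point part separately, and the question of \cite{KK} is not settled in that case. The proof also relies on compactness, and gives no explicit bound on the number or on the lengths of the vectors $v_j$.
\par
Finally, it is natural to ask whether the alternative of Theorem \ref{thm:gap} repeats itself inside each of the hyperplanes (\ref{eq:planes}). If it does, the spectrum of every FLC pattern is a locally finite union of affine subspaces.

\section*{Appendix A}
For a countable abelian group $G$, the set $\beta G$ of ultrafilters on $G$ is a compact right topological semigroup. We use the following standard facts \cite{HS}. Idempotents are ordered by setting $p\le q$ if $pq=qp=p$.
\begin{itemize}
\item Below every idempotent there is a minimal one, and every left ideal contains a minimal idempotent.
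\item An idempotent $p$ is minimal if and only if $\beta G\,p$ is a minimal left ideal. In this case $p\in\beta G\,p'p$ for every $p'\in\beta G$.
\item A homomorphism of groups extends to a continuous homomorphism of these semigroups, and an inclusion $K\subset G$ extends to an inclusion $\beta K\subset\beta G$. If $K$ has finite index, then $\beta K$ contains all idempotents of $\beta G$.
\end{itemize}
If $G$ acts by translations on a compact set of functions with finitely many values, then $\beta G$ acts on it by
$$
pz=p\text{-}\!\lim_gT_gz,\qquad(pq)z=p(qz).
$$
These operators are additive and commute with translations.
\par
In Section \ref{sec:known}, $G$ is a quotient of the free abelian group $\Z W$, and we use the following consequence. Suppose that every point of the compact set is fixed by all minimal idempotents. Then the restrictions of its points to $\Z W$ form a finite subshift.
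\par
Indeed, an infinite subshift contains distinct points which agree on arbitrarily large balls. Centring them at a nearest point of disagreement and passing to a limit, we find $z$ and $z'$ with $z(0)\ne z'(0)$ which agree on a half-space of $\Z W$. The ultrafilters $p$ such that $pz$ and $pz'$ agree on $\Z W$ then form a non-empty left ideal. It contains a minimal idempotent, which fixes both $z$ and $z'$. This contradicts $z(0)\neq z'(0)$.

\section*{Appendix B}
\begin{proposition}
\label{prop:recurrence}
Fix a non-zero subspace $F\subset E$, a finite set of weights, a constant $C$, an integer $u$ and a radius $R$. There is a finite collection of bases of $F$, contained in $L$, with the following property. Let $y_1,\dots,y_u$ be functions on $L\cap F$ with these weights, each supported on a sheet with constant $C$. Then there are bases $B_1,\dots,B_r$ in the collection, with $r\le u$, and a ball of radius $R$ in $F$ on which
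$$
\Delta_{v_1}\cdots\Delta_{v_r}y_a=0
$$
for all $a$ and all $v_b\in B_b$.
\end{proposition}
\begin{proof}
Let $\Omega$ be the compact space of Section \ref{sec:model}, constructed for $F$ and $L\cap F$. The orbit closure of any point of $\Omega^u$ under the diagonal action of $F$ contains a uniformly recurrent point $(x_1,\dots,x_u)$. Number its components so that $x_1,\dots,x_r$ are the non-zero ones. All balls below are centred at the origin. Choose $\rho_1\ge R+u+1$ such that the ball of radius $\rho_1$ meets the support of each of $x_1,\dots,x_r$.
\par
Suppose that $\rho_b$ has been chosen, $b\le r$. By uniform recurrence, there is a relatively dense set of vectors $v$ such that, on the ball of radius $\rho_b+1$,
$$
T_vx_a=T_{e_a}x_a\quad\text{for all }a,\text{ with some }|e_a|<1/2.
$$
Replace $v$ by $v-e_b$. The same identities then hold on the ball of radius $\rho_b$, with $|e_a|<1$ and $e_b=0$. The new vector $v$ is a difference of two points of the support of $x_b$, so it belongs to $L$. These vectors are still relatively dense, and we choose a basis $B_b$ among them. Put $\rho_{b+1}=\rho_b+\max_{v\in B_b}|v|$.
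\par
Consider $\Delta_{v_1}\cdots\Delta_{v_r}x_b$ on the ball of radius $R+1$, and expand all factors except $\Delta_{v_b}$. Starting from the largest index, each translation by $v_c$ with $c>b$ can be replaced by a translation of length less than $1$. What remains is a sum, with signs, of values of $\Delta_{v_b}x_b$ at points of the ball of radius $\rho_b$. All these values are zero.
\par
The same identities therefore hold on the ball of radius $R$ for all points of $\Omega^u$ close enough to $(x_1,\dots,x_u)$. So the chosen bases serve, with a suitably translated ball, for a whole neighbourhood of the initial point. Finitely many such neighbourhoods cover $\Omega^u$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{KK}
P.~Kalugin and A.~Katz.
\newblock Constraints on pure point diffraction on aperiodic point patterns of finite local complexity.
\newblock arXiv preprint, 2021.

\bibitem{TZS}
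S.~Torquato, G.~Zhang, and F.~H. Stillinger.
\newblock Ensemble theory for stealthy hyperuniform disordered ground states.
\newblock {\em Physical Review X}, 5:021020, 2015.

\bibitem{KL21}
M.~N. Kolountzakis and N.~Lev.
\newblock Tiling by translates of a function: results and open problems.
\newblock {\em Discrete Analysis}, Paper No.~12, 2021.

\bibitem{BSW}
A.~Borichev, M.~Sodin, and B.~Weiss.
\newblock Spectra of stationary processes on $\Z$.
\newblock arXiv:1701.03407, 2017.

\bibitem{IK}
A.~Iosevich and M.~N. Kolountzakis.
\newblock Periodicity of the spectrum in dimension one.
\newblock {\em Analysis \& PDE}, 6:819--827, 2013.

\bibitem{KL16}
M.~N. Kolountzakis and N.~Lev.
\newblock On non-periodic tilings of the real line by a function.
\newblock {\em International Mathematics Research Notices}, 2016(15):4588--4601, 2016.

\bibitem{LR}
R.~Lachi\`eze-Rey.
\newblock Maximal rigidity of random measure and uniqueness pairs: stealthy processes, quasicrystals and periodicity.
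\newblock arXiv:2512.10686, 2025.

\bibitem{LO}
N.~Lev and A.~Olevskii.
\newblock Fourier quasicrystals and discreteness of the diffraction spectrum.
\newblock {\em Advances in Mathematics}, 315:1--26, 2017.

\bibitem{KS}
J.~Kari and M.~Szabados.
\newblock An algebraic geometric approach to Nivat's conjecture.
\newblock {\em Information and Computation}, 271:104481, 2020.

\bibitem{Bh}
S.~Bhattacharya.
\newblock Periodicity and decidability of tilings of $\Z^2$.
\newblock {\em American Journal of Mathematics}, 142:255--266, 2020.

\bibitem{GT21}
R.~Greenfeld and T.~Tao.
\newblock The structure of translational tilings in $\Z^d$.
\newblock {\em Discrete Analysis}, Paper No.~16, 2021.

\bibitem{HK}
P.~Herva and J.~Kari.
\newblock An algebraic approach to periodicity and complexity of Delone sets.
\newblock arXiv:2504.20709, 2025.

\bibitem{DGGM}
J.~de~Dios~Pont, J.~Greb\'ik, R.~Greenfeld, and J.~Madrid.
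\newblock Translational tilings by axis-parallel polygonal sets.
\newblock arXiv:2610.15785, 2026.

\bibitem{BL}
M.~Boyle and D.~Lind.
\newblock Expansive subdynamics.
\newblock {\em Transactions of the American Mathematical Society}, 349:55--102, 1997.

\bibitem{KM}
J.~Kari and E.~Moutot.
\newblock Decidability and periodicity of low complexity tilings.
\newblock {\em Theory of Computing Systems}, 67:125--148, 2023.

\bibitem{BFHK}
V.~Bergelson, H.~Furstenberg, N.~Hindman, and Y.~Katznelson.
\newblock An algebraic proof of van der Waerden's theorem.
\newblock {\em L'Enseignement Math\'ematique}, 35:209--215, 1989.

\bibitem{Gl}
E.~Glasner.
\newblock Topological ergodic decompositions and applications to products of powers of a minimal transformation.
\newblock {\em Journal d'Analyse Math\'ematique}, 64:241--262, 1994.

\bibitem{La}
J.~C. Lagarias.
\newblock Geometric models for quasicrystals I. Delone sets of finite type.
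\newblock {\em Discrete \& Computational Geometry}, 21:161--191, 1999.

\bibitem{GT24}
R.~Greenfeld and T.~Tao.
\newblock A counterexample to the periodic tiling conjecture.
\newblock {\em Annals of Mathematics}, 200:301--363, 2024.

\bibitem{KuSa}
P.~Kurasov and P.~Sarnak.
\newblock Stable polynomials and crystalline measures.
\newblock {\em Journal of Mathematical Physics}, 61:083501, 2020.

\bibitem{HS}
N.~Hindman and D.~Strauss.
\newblock {\em Algebra in the Stone--\v{C}ech Compactification}.
\newblock De Gruyter, Berlin, second edition, 2012.

\end{thebibliography}
\end{document}
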